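\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{Main}{Main Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\hn}{\hat{\mathfrak n}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\M}{\mathsf M}
\newcommand{\ip}[1]{\langle #1\rangle}
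\newcommand{\ab}{|\cdot|}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title[Poles of degenerate Eisenstein series]{Poles of Degenerate Eisenstein Series on Split Groups for Arbitrary Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Eisenstein series induced from a finite-order character of a maximal parabolic subgroup of a split, simple, simply-connected group over a number field. We bound the order of its poles in $\Real(s)>0$ by an explicit multiplicity on the dual side. The bound holds for every $K$-finite section, with no restriction at the Archimedean places. If finitely many explicit $L$-values are non-zero, we show that the bound is attained and decide whether the residue is square-integrable. An example in type $E_6$ shows that this condition cannot be omitted.
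\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a split, simple, simply-connected group over a number field $F$. Let $P$ be a maximal parabolic subgroup, with Levi subgroup $M$ and fundamental weight $\omega$, and let $\chi$ be a Hecke character of finite order. A $K$-finite holomorphic section $f_s$ of the normalized induction $I_P(s,\chi)=\operatorname{Ind}_{P(\mathbb A)}^{G(\mathbb A)}(\chi\ab^s\circ\omega)$ defines the degenerate Eisenstein series
\[
\cE_P(f,s,g)=\sum_{\gamma\in P(F)\backslash G(F)}f_s(\gamma g).
\]
We study the poles of its meromorphic continuation in $\Real(s)>0$.

The answer is stated on the dual side. The cocharacter $\omega$ grades the nilradical of the dual parabolic subalgebra as $\bigoplus_{j\ge1}\mathfrak r_j$. Under a principal $SL_2$ of $\hat M$, write
\[
\mathfrak r_j=\bigoplus_{k\ge0}V_k^{\oplus m(j,k)},\qquad \dim V_k=k+1,
\]
and set $m(j,k)=0$ for $k\notin\mathbb Z_{\ge0}$. Given $s_0$, put
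\[
d=\sum_{j:\ \chi^j=1}m(j,2js_0-2),\qquad d'=\sum_{j:\ \chi^j=1}m(j,2js_0),\qquad \nu=s_0\omega+\rho_M,
\]
where $\rho_M$ is half the sum of the positive roots of $M$.

\begin{Main}
Let $\Real(s_0)>0$.
\begin{enumerate}
\item For every section $f$, the function $(s-s_0)^d\cE_P(f,s,g)$ is holomorphic at $s_0$.
\item Suppose that $d>0$ and that
\begin{equation}\tag{H}
L\big(\ip{\nu,\gamma},\chi^{\ip{\omega,\gamma}}\big)\ne0\quad\text{for every coroot $\gamma$ with }0<\ip{\nu,\gamma}<1.
\end{equation}
Then some section has a pole of order exactly $d$.
\item Under the assumptions of (2), the residual representation, spanned by the limits of $(s-s_0)^d\cE_P(f,s,\cdot)$, is square-integrable if and only if $d=d'+1$.
\end{enumerate}
\end{Main}

Condition (H) is empty when $\nu$ is integral, as it is at every pole for the classical groups. It also holds when $F=\mathbb Q$ and $\chi=1$. Without (H), statement (2) is false: for $E_6$, $P_4$ and $\chi^2=1$, the point $s_0=1$ has $d=1$, and it is a pole if and only if $L(\frac12,\chi)\ne0$ (Proposition \ref{E6}).

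The paper is arranged as follows.
\begin{itemize}
\item Section 1 fixes notation and recalls the constant term.
\item Section 2 deduces the Main Theorem from a local statement, Theorem \ref{local}. It says that the normalized intertwining operators at any place define cohomology classes on a Springer fibre.
\item Section 3 gives the results for the groups of type $E_n$.
\item Appendix A proves the local statement. The real places take most of the work.
\end{itemize}
Three questions are not treated: the exact order when (H) fails, beyond the example above; characters of infinite order; and the decomposition of the residues into irreducible representations.

The closest earlier results are the following.
\begin{itemize}
\item Halawi and Segal \cite{HS} computed the poles for $E_6$, $E_7$ and $E_8$ by machine. At Archimedean places they either restrict to sections generated by the spherical vector or assume a conjecture. At two points of $E_8$ they assume that a local co-socle is irreducible. They also make assumptions on $\epsilon$-factors and on $\zeta_F(\frac12)$.
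\item Hegde \cite{He1,He2} found the formula for $d$ in the case of the spherical section with $\chi=1$, for all split groups. Proposition \ref{E6} shows that the non-vanishing assertion of \cite[Theorem 1]{He2} needs a hypothesis such as (H) over a general number field.
\item For arbitrary sections, Hsu \cite{Hsu} bounds the poles case by case for the classical groups and $G_2$. Earlier families were treated by Kudla and Rallis \cite{KR} and by Hanzer and Savin \cite{HaS}.
\end{itemize}

The idea of writing spherical constant terms as equivariant integrals over Springer fibres is due to Kazhdan and Okounkov \cite{KO}. Hegde \cite{He3} used it to prove the square-integrability of spherical residues. What is added here is the treatment of arbitrary vectors. At finite places our local statement is close to the geometric description of standard modules in \cite{KL}. The variety used at real places is suggested by \cite{ABV,So2}; compare \cite{GR} for complex groups.

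\section{Background Theory}

\subsection{Groups and characters}
Fix a Borel subgroup $B=TU\subset P$ with $T\subset M$. Let $W$ be the Weyl group and $w_M$ the longest element of $W_M$. Let $\hat G\supset\hat T$ be the dual group and torus, with
\[
\hg=\hn^-\oplus\fa\oplus\hn,\qquad \fa=X^*(T)\otimes\C,
\]
and Killing form $(\,,)$. We write $\Phi$ for the roots of $\hat G$, that is, the coroots of $G$. Unless stated otherwise, ``root'' means an element of $\Phi$. Put $j(\gamma)=\ip{\omega,\gamma}$ and $\Phi_P=\{\gamma:j(\gamma)>0\}$. Let $\Phi_M\supset\Delta_M$ be the roots and simple roots of $\hat M$. The principal nilpotent element $e=\sum_{\alpha\in\Delta_M}e_\alpha$ has neutral element $2\rho_M$.

Fix $s_0$ with $\Real(s_0)>0$, and put $t=s-s_0$ and $\eta_s=s\omega+\rho_M=\nu+t\omega$. Let $\xi=(\chi\circ\omega)\ab^\nu$, a character of $T(\mathbb A)$, and let
\[
\xi_\gamma=\xi\circ\gamma=\chi^{j(\gamma)}\ab^{\ip{\nu,\gamma}}.
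\]
For a Hecke quasi-character $\theta$, let $\hg(\theta)$ be the sum of the root spaces with $\xi_\gamma=\theta$, together with $\fa$ if $\theta=1$. Put
\[
\fh=\hg(1),\qquad \fv=\hg(\ab)\ni e.
\]
Let $H\subset\hat G$ be the connected subgroup with Lie algebra $\fh$. Its Weyl group $W_H$ fixes $\xi$.

\begin{Lem}\label{sl2}
\begin{enumerate}
\item The positive roots with $\Real\ip{\nu,\gamma}<0$ lie in $\Phi_P$, and $\operatorname{ad}e$ is injective on the sum of their root spaces.
\item Let $n_i=\#\{\gamma\in\Phi_P:\xi_\gamma=\ab^i\}$. Then $n_1-n_0=d$, $n_0-n_{-1}=d'$ and $\dim\fh-\dim\fv=d'+1-d$.
\end{enumerate}
\end{Lem}

\begin{proof}
On a summand $V_k\subset\mathfrak r_j$, the eigenvalues of $\nu$ are $js_0-\frac k2,\dots,js_0+\frac k2$. The kernel of $\operatorname{ad}e$ is the top eigenspace, whose eigenvalue has positive real part. This gives (1) and the first two equalities. For the third, note that $\Phi_M$ contributes nothing to $\fh$ and $\dim\fa-1$ roots to $\fv$.
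\end{proof}

\subsection{Intertwining operators}
We use the standard additive character $\psi$, self-dual measures and Tits' representatives of $W$. Let $I_v(\lambda)$ be the principal series induced from $(\chi_v\circ\omega)\ab^\lambda$. Let $N_v(w,\lambda)$ be the standard intertwining operator multiplied by
\[
\prod_{\gamma>0,\ w\gamma<0}\frac{\epsilon_v(0,\theta_\gamma,\psi_v)L_v(1,\theta_\gamma)}{L_v(0,\theta_\gamma)},\qquad \theta_\gamma=\chi_v^{j(\gamma)}\ab^{\ip{\lambda,\gamma}}.
\]
The same notation is used for Weyl translates of the inducing character, and $N=\bigotimes_vN_v$. We use the following standard facts \cite{KS,Sh}.
\begin{itemize}
\item The cocycle relation $N_v(ww',\lambda)=N_v(w,w'\lambda)N_v(w',\lambda)$ holds.
\item The rank-one factor attached to $\gamma$ is holomorphic except for simple poles where $L_v(1,\theta_\gamma)=\infty$. It is the identity when $\theta_\gamma=1$.
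\item In the compact picture, $N_v(w_M,\eta_s)$ does not depend on $s$. Its image is $I_P(s,\chi)_v\subset I_v(w_M\eta_s)$.
\item Normalized spherical vectors are preserved at the Archimedean places and at almost all finite places.
\end{itemize}
Conjugating $s_\beta$ to a simple reflection, we obtain
\begin{equation}\label{wall}
\xi_{\beta,v}=1\quad\Longrightarrow\quad N_v(ws_\beta,\nu+\delta)=N_v(w,\nu+\delta)\ \text{ for generic }\delta\in\ker\beta.
\end{equation}

\subsection{The constant term formula}
Let $W^e=\{w:w\Delta_M<0\}$. For $w\in W^e$, let $N_w(s)$ be the restriction of $N(ww_M,w_M\eta_s)$ to $I_P(s,\chi)$. By the functional equation of the completed Hecke $L$-functions, the constant term of $\cE_P(f,s,\cdot)$ along $B$ is
\begin{equation}\label{CT}
\sum_{w\in W^e}r_w(s)N_w(s)f_s,\qquad
r_w(s)=\prod_{\gamma\in\Phi_P,\ w\gamma<0}\frac{L(1-\ip{\eta_s,\gamma},\chi^{-j(\gamma)})}{L(1+\ip{\eta_s,\gamma},\chi^{j(\gamma)})}.
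\end{equation}
The series has cuspidal support on $B$, so it has the same order at $s_0$ as \eqref{CT}. By Langlands' criterion, a residue is square-integrable if and only if the real part of each of its exponents is a combination of the simple roots of $G$ with all coefficients negative \cite[I.3.4, I.4.11]{MW}.

\section{Poles of Degenerate Eisenstein Series: The Method}

\subsection{Equivalence classes and Springer fibres}
Let $R=\C[[\fa]]$, with variable $\delta$, and regard roots as elements of $R$. Equivariant cohomology has complex coefficients and is completed by degree, so $H^*_{\hat T}(\mathrm{pt})=R$; see \cite{AF} for the facts we use. The circle $\bS=\omega(S^1)\subset\hat T$ fixes $e$. Restriction from $\hat T$ to $\bS$ is the substitution $\delta=t\omega$. Euler classes are denoted by $\eu$.

Let $\fb_w\subset\hg$ be the Borel subalgebra containing $\fa$ with roots $\{\gamma:w\gamma<0\}$. For a class $c=wW_H$, put
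\[
\cF_c=H\cdot\fb_w,\qquad Y_c=\{\fb\in\cF_c:e\in\fb\}.
\]
Then $\cF_c$ is a flag variety of $H$. No root of $H$ lies in $\Phi_M$, so the fixed points of both $\hat T$ and $\bS$ are the $\fb_w$ with $w\in c$. Such a point lies in $Y_c$ exactly when $w\in W^e$. Restriction to the fixed points gives
\begin{equation}\label{GKM}
H^*_{\hat T}(\cF_c)=\{(x_w)\in R^c:\ x_w\equiv x_{ws_\beta}\bmod\beta\text{ for all roots $\beta$ of }H\}.
\end{equation}
This ring contains $(p(w\delta))_w$ for every $p\in R$, and these classes span the ordinary cohomology of $\cF_c$.

Let $\cA_c\subset\C[[t]]^{c\cap W^e}$ consist of the restrictions to the fixed points of classes in $H^*_{\bS}(\Omega)$, where $\Omega$ runs over the $\bS$-stable open neighbourhoods of $Y_c$. This is a $\C[[t]]$-\emph{algebra}, which lets us treat the places of $F$ one at a time.

Let $\cQ$ be the vector bundle on $\cF_c$ with fibre $\fv/(\fv\cap\fb)$. Every element of $\fv$ gives a section of $\cQ$, and $Y_c$ is the zero locus of $e$. We call $c$ \emph{dense} if the closed set $H\cdot(\fv\cap\fb_w)$ is all of $\fv$.

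\begin{Lem}\label{integral}
For $y\in\cA_c$, the sum
\[
\sum_{w\in c\cap W^e}y_w\,\frac{\eu(\cQ)_w}{\eu(T\cF_c)_w}
\]
lies in $\C[[t]]$. If $c$ is not dense, it lies in $t\,\C[[t]]$.
\end{Lem}

\begin{proof}
The section $e$ refines $\eu(\cQ)$ to a class supported on $Y_c$. Its product with $y\in H^*_{\bS}(\Omega)$ extends by zero to $\cF_c$. By the localization formula, the integral of this product is the given sum. Its value at $t=0$ is the non-equivariant integral, which is unchanged by a small perturbation of $e$ in $\fv$. If $c$ is not dense, there are such perturbations without zeros.
\end{proof}

Now fix $c$ and $w_*\in c$, and put $\fb_*=\fb_{w_*}$. The next lemma produces all the elements of $\cA_c$ that we need.

\begin{Lem}\label{sphere}
Let $Z$ be an $H$-variety, $\pi:Z\to\hg$ an equivariant map and $z_0\in Z$ a $\hat T$-fixed point. Let $E$ be an $n$-dimensional complex representation of $\bS$ without invariants. Suppose that $\sigma:(E\times E^*,0)\to(Z,z_0)$ is an $\bS$-equivariant holomorphic germ with
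\begin{equation}\label{quadratic}
\big(e,\pi\sigma(a,a^*)\big)=a^*(a)+(\text{terms of order}\ge3).
\end{equation}
Let $x\in H^*_{\hat T}(Z)$ vanish on $Z\setminus\pi^{-1}(\fb_*)$, and put $x^\flat_{w_*u}(\delta)=x|_{uz_0}(u\delta)$ for $u\in W_H$. Then $x^\flat\in H^*_{\hat T}(\cF_c)$, and $\big(t^{-n}x^\flat_w(t\omega)\big)_w\in\cA_c$.
\end{Lem}

\begin{proof}
Let $B_*\subset H$ be the stabilizer of $\fb_*$. Since $H\times_{B_*}Z\cong\cF_c\times Z$, we have $H^*_{\hat T}(Z)=H^*_H(\cF_c\times Z)$. The class corresponding to $x$ vanishes on $\{(\fb,z):\pi(z)\notin\fb\}$, and it restricts to $x^\flat$ on $\cF_c\times\{z_0\}$.

Choose an invariant Hermitian form on $E$, and let $\bar a\in E^*$ be the functional defined by $a$. Let $S\subset E$ be a small sphere, mapped to $Z$ by $a\mapsto\sigma(a,\bar a)$. By \eqref{quadratic}, $(e,\pi(\cdot))$ does not vanish on $S$. On the other hand, $(e,\fb)=0$ for $\fb\in Y_c$. Hence $\Omega=\{\fb:\pi(S)\cap\fb=\emptyset\}$ is an $\bS$-stable neighbourhood of $Y_c$, and our class vanishes on $\Omega\times S$.

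The map $S\to Z$ is equivariantly homotopic to the constant map $z_0$. So the pull-back of $x^\flat$ to $\Omega\times S$ is zero. By the Gysin sequence, $x^\flat|_\Omega$ is divisible by $\eu(E)\in\C^\times t^n$.
\end{proof}

\subsection{Holomorphicity of the local operators}
The following theorem is proved in Appendix A.

\begin{Thm}\label{local}
For every place $v$, every $K_v$-finite holomorphic section $f$ of $I_P(s,\chi)_v$ and every class $c$,
\[
\big(N_{w,v}(s)f_s(1)\big)_{w\in c\cap W^e}\in\cA_c .
\]
In particular, each $N_{w,v}(s)$ is holomorphic in $\Real(s)>0$.
\end{Thm}

\subsection{Reduction of the orders of poles}

\begin{Prop}\label{scalar}
There is $y\in\cA_c$ such that, for $w\in c\cap W^e$,
\[
r_w(s)=t^{-d}\,y_w\,\frac{\eu(\cQ)_w}{\eu(T\cF_c)_w}.
\]
If $s_0$ is real and {\rm(H)} holds, then $y$ is the restriction of an invertible class on $\cF_c$.
\end{Prop}

\begin{proof}
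Put $\ell_\gamma(\delta)=L(1-\ip{\nu+\delta,\gamma},\chi^{-j(\gamma)})$. Then
\begin{equation}\label{rw}
r_w(s)=\prod_{\gamma\notin\Phi_M,\ w\gamma<0}\ell_\gamma(t\omega)\Big/\prod_{\gamma\in-\Phi_P}\ell_\gamma(t\omega).
\end{equation}
Let $o(\theta)$ be the order of vanishing of $L(z,\theta)$ at $z=0$, and put $\theta'=\ab\theta^{-1}$. Then $o(\theta)=o(\theta')$ and $o(1)=o(\ab)=-1$. For all other $\theta$ we have $o(\theta)\ge0$, with equality unless $0<\Real\theta<1$.

Write $\ell_\gamma$ as $\gamma^{o(\xi_\gamma)}$ times a unit. The product of these units over all $\gamma$ with $w\gamma<0$ is a power series in $w\delta$ depending only on $c$, hence an invertible class. The units with $\gamma\in\Phi_M$ contribute a constant when $\delta=t\omega$ and $w\in W^e$. It remains to consider the powers of the roots.

Up to non-zero constants independent of $w$, the roots with $\xi_\gamma=1$ contribute $t^{n_0}/\eu(T\cF_c)_w$ to \eqref{rw}. Those with $\xi_\gamma=\ab$ contribute $t^{-n_1}\eu(\cQ)_w$. By Lemma \ref{sl2}, $n_1-n_0=d$. The remaining roots contribute $\prod_{0<\Real\theta<1}z(\theta)_w^{o(\theta)}$, where
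\[
z(\theta)_w=t^{-\dim(\hn^-\cap\hg(\theta))}\eu\big(\fb_w\cap\hg(\theta)\big).
\]
Under (H) this product is $1$.

In general, we claim that $z(\theta)z(\theta')\in\cA_c$. Apply Lemma \ref{sphere} to
\[
Z=\hg(\theta^{-1})\oplus\hg(\theta'^{-1}),\qquad\pi(a,a')=[a,a'],\qquad z_0=0,
\]
with $x$ the Thom class of the subspace $Z\cap(\fb_*\oplus\fb_*)$. Then $x^\flat_w$ is the product of the Euler classes in $z(\theta)_w$ and $z(\theta')_w$, up to a fixed sign. The quadratic form $(e,[a,a'])$ is $\bS$-invariant, so it vanishes on $E=Z\cap(\hn\oplus\hn)$ and on $Z\cap(\hn^-\oplus\hn^-)$. By Lemma \ref{sl2}(1), the latter space contains an $\bS$-stable subspace dual to $E$. Taking $\sigma$ to be the inclusion proves the claim.

Finally, if $\theta=\theta'$, then $\theta\ab^{-1/2}$ is trivial or quadratic. Its root number is $1$, so $o(\theta)$ is even. Thus the whole product lies in $\cA_c$.
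\end{proof}

\begin{proof}[Proof of the Main Theorem (1)]
We may take $f$ standard and factorizable. Evaluate \eqref{CT} at $ak$, with $a\in T(\mathbb A)$ and $k\in K$. The terms with $w\in c$ give
\begin{equation}\label{class}
(w_*\xi)(a)\,|a|^\rho\sum_{w\in c\cap W^e}r_w(s)\,|a|^{tw\omega}\prod_vN_{w,v}(s)f_{v,s}(k_v).
\end{equation}
Almost all local factors equal $1$. The others lie in $\cA_c$ by Theorem \ref{local}, and so does $(|a|^{tw\omega})_w$. By Proposition \ref{scalar} and Lemma \ref{integral}, the pole of \eqref{class} has order at most $d$.
\end{proof}

\subsection{Exponents of the residue}

\begin{Prop}\label{exponents}
Assume $d>0$ and {\rm(H)}. Then $w_*\xi$ is an exponent of the residual representation if and only if $w_*W_H$ is dense.
\end{Prop}

If $w_*\nu$ is antidominant, then $\fv\subset\fb_*$, so the class is dense. Thus the proposition implies part (2) of the Main Theorem.

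\begin{proof}
The set $C=\{w:w\xi=w_*\xi\}$ is a union of classes. The stabilizer of $\xi$ normalizes $H$ and $\fv$, so either all of them are dense or none is. In the second case Lemma \ref{integral} shows that the exponent does not occur.

Suppose that they are dense and that the exponent does not occur. Varying $a$ in \eqref{class}, we find that
\[
\lim_{t\to0}t^d\sum_{w\in C\cap W^e}r_w(s)\,p(tw\omega)\,N(w,\eta_s)\tilde f(k)=0
\]
for all $p\in R$, all $k\in K$ and all standard sections $\tilde f$ of the principal series.

Let $u$ be the shortest element making $uw_*\nu$ antidominant. The operator $N(u,\cdot)$ is holomorphic at $w_*\nu$, so we may replace $N(w,\eta_s)$ by $N(uw,\eta_s)$ in this identity. Every positive root inverted by $uw$ has $\ip{\nu,\gamma}\ge0$. Hence $N(uw,\nu+\delta)$ is holomorphic at $\delta=0$. By \eqref{wall} and \eqref{GKM}, the values $N(uw,\nu+\delta)\tilde f(k)$ form a class on each $\cF_c$ with $c\subset C$.

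A generic element of $\fv$ is a transverse section of $\cQ$ with non-empty zero locus. So $\eu(\cQ)\ne0$ in the ordinary cohomology of $\cF_c$. By Poincar\'e duality there is a homogeneous $p$, of degree $\dim\cF_c-\operatorname{rk}\cQ$, with $\int p(w\delta)\eu(\cQ)\ne0$ on one of these varieties. For this $p$, Proposition \ref{scalar} and the localization formula turn the identity into a non-trivial linear relation between the operators $N(uw_c,\nu)$, where $w_c$ runs over representatives of $C/W_H$.

We show that no such relation exists. Precompose with the normalized operator from the dominant conjugate $\nu_+$ of $\nu$, and let $L$ be the Levi subgroup determined by $\nu_+$. At each place the resulting operators have the form $J\circ N_v(\tau_c)$. Here $J$ is the Langlands operator, up to an isomorphism, and $N_v(\tau_c)$ is induced from an automorphism of a unitary principal series of $L(F_v)$. The operator $J$ is non-zero on the representation induced from each irreducible summand. So all the local operators are non-zero.

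By Chebotarev's theorem, choose a finite place $v$ where $\chi_v$ has the same order as $\chi$. There $\xi_{\gamma,v}=1$ only for roots of $H$, so the $\tau_c$ are distinct in the Knapp--Stein $R$-group. Their operators are therefore linearly independent \cite{Ke}, and they remain so after composition with $J$. Hence the global operators are linearly independent, a contradiction.
\end{proof}

\subsection{Square-integrability of the residue}

\begin{proof}[Proof of the Main Theorem (3)]
The reductive Lie algebra $\bigoplus_{i\in\mathbb Z}\hg(\ab^i)$ is $\mathbb Z$-graded, so $H$ has an open orbit in $\fv$ \cite{Vi}. A class $wW_H$ is dense exactly when $\fb_w$ meets this orbit. For $e'$ in the orbit, choose a graded $\mathfrak{sl}_2$-triple $(e',h',f')$. The centralizer $\fs$ of $e'$ in $\fh$ contains $\nu-h'/2$. It has dimension $d'+1-d$ by Lemma \ref{sl2}.

Suppose that $\fs=0$, so that $\nu=h'/2$, and let $e'\in\fb_w$. We argue as in \cite{KL,He3}. For a fundamental weight $\varpi$ of $\hg$, a $\fb_w$-highest vector of weight $-w^{-1}\varpi$ is killed by $e'$. Hence $\ip{w\nu,\varpi}\le0$. If equality holds, the triple lies in the parabolic subalgebra $\fq$ stabilizing the line of that vector. Let $x\in\fa$ be a non-zero central element of the Levi factor of $\fq$. By complete reducibility, the triple centralizes an element of $x+\operatorname{nil}(\fq)$. The component of this element in $\fh$ is a non-zero element of $\fs$, which is impossible. So $\ip{w\nu,\varpi}<0$ for all $\varpi$, and the residue is square-integrable.

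Suppose that $\fs\ne0$. There is a non-zero semisimple $y\in\fh$, with real eigenvalues, which centralizes the triple and has $(\nu,y)\ge0$. Indeed, take $y=\nu-h'/2$ if this is non-zero. Otherwise $\fs$ is reductive and orthogonal to $\nu$, and we take $y$ in a Cartan subalgebra of $\fs$. After conjugation by $H$, both $y$ and $h'$ lie in $\fa$. Choose $w$ so that $wy$ is dominant and so that $w\gamma<0$ whenever $\ip{y,\gamma}=0$ and $\ip{h',\gamma}>0$. Then $e'\in\fb_w$, so $w\xi$ is an exponent by Proposition \ref{exponents}. Since $(w\nu,wy)\ge0$, Langlands' criterion fails.
\end{proof}

\section{Results for $E_n$}

The table lists the integers $k$ with $V_k\subset\mathfrak r_j$, with multiplicity. Semicolons separate $j=1,2,\dots$, and the labelling is Bourbaki's. The resulting values of $d$ are the orders tabulated in \cite{HS}.
\[
\begin{array}{l|l|l}
E_6&P_1,P_6&10,4\\
&P_2&9,5,3;\ \ 0\\
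&P_3,P_5&7,5,3,1;\ \ 4\\
&P_4&5,3,3,1,1;\ \ 4,2,0;\ \ 1\\\hline
E_7&P_1&15,9,5;\ \ 0\\
&P_2&12,8,6,4,0;\ \ 6\\
&P_3&9,7,5,3,1;\ \ 8,4,0;\ \ 1\\
&P_4&6,4,4,2,2,0;\ \ 6,4,2,2;\ \ 4,2;\ \ 2\\
&P_5&8,6,4,4,2,0;\ \ 6,4,2;\ \ 4\\
&P_6&11,9,5,3;\ \ 8,0\\
&P_7&16,8,0\\\hline
E_8&P_1&21,15,11,9,3;\ \ 12,0\\
&P_2&15,11,9,7,5,3;\ \ 12,8,4,0;\ \ 7\\
&P_3&11,9,7,5,3,1;\ \ 12,8,6,4,0;\ \ 7,5;\ \ 6\\
&P_4&7,5,5,3,3,1;\ \ 8,6,4,4,2,0;\ \ 7,5,3,1;\ \ 6,4,2;\ \ 3,1;\ \ 4\\
&P_5&9,7,5,5,3,3,1;\ \ 8,6,4,4,2,0;\ \ 7,5,3,1;\ \ 6,2;\ \ 3\\
&P_6&12,10,8,6,4,2;\ \ 10,8,6,2;\ \ 10,4;\ \ 2\\
&P_7&17,15,9,7,1;\ \ 16,8,0;\ \ 1\\
&P_8&27,17,9;\ \ 0
\end{array}
\]
The weight $\nu$ is integral, and so (H) is empty, when $2s_0\equiv k\pmod2$ for the $k$ occurring in $\mathfrak r_1$. This covers the two points left conditional in \cite{HS}.

\begin{Cor}
Let $G=E_8$ and $\chi=1$, over any number field. At $s_0=\frac12$, the pole of $\cE_{P_2}$ has order exactly $1$ and that of $\cE_{P_5}$ has order exactly $4$. Both residues are square-integrable.
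\end{Cor}

In fact $\nu$ is integral at every pole for $(E_8,P_2)$. So the list of poles conjectured by Ginzburg and Hundley \cite[Conjecture 2]{GH} holds for every $\chi$ of finite order, without the assumptions of \cite{HS}.

\begin{Prop}\label{E6}
Let $G=E_6$, $P=P_4$, $\chi^2=1$ and $s_0=1$, so that $d=1$. Some section has a pole at $s_0$ if and only if $L(\frac12,\chi)\ne0$.
\end{Prop}

There are number fields with $\zeta_F(\frac12)=0$ \cite{Ar}, so both alternatives occur.

\begin{proof}
The roots with $\ip{\nu,\gamma}\notin\mathbb Z$ are those with $j(\gamma)$ odd. Hence (H) says exactly that $L(\frac12,\chi)\neq0$. Suppose that it fails, and put $\theta=\chi\ab^{1/2}$. Then $o(\theta)\ge2$. The table gives $\dim\hg(\theta)=8$, $\dim(\hn^-\cap\hg(\theta))=3$ and $n_1=2$.

In the basis of fundamental weights, $\nu=(1,1,1,-\frac32,1,1)$. The element $s_2s_3s_5s_4$ takes $2\nu$ to $(1,1,1,0,1,1)$, the weighted diagram of the orbit $A_4+A_1$. So for generic $e'\in\fv$ the form $(e',[a,a'])$ on $\hg(\theta^{-1})$ is non-degenerate. If $e'\in\fb$, then $\fb\cap\hg(\theta^{-1})$ is isotropic, and therefore $\dim(\fb\cap\hg(\theta))\ge4$.

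It follows from \eqref{rw} that, for $w$ in a dense class, the half-integral roots give $r_w$ a zero of order at least $2$. By \eqref{CT}, the integral roots give a pole of order at most $n_1=2$. So these terms are holomorphic, by Theorem \ref{local}. The other classes contribute no pole, by Lemma \ref{integral}.
\end{proof}

\begin{Rem}
For $E_8$ with $\chi$ quadratic, the points $(P_5,1)$ and $(P_6,\frac12)$ have $(d,d')=(2,2)$ and $(1,1)$. When $L(\frac12,\chi)\ne0$, these residues are therefore not square-integrable. This differs from the corresponding entries in \cite{HS}.
\end{Rem}

\begin{Rem}
For classical $G$, the inequality $d>0$ forces $\nu$ to be integral. This is clear if $\mathfrak r_1$ contributes to $d$. Otherwise $\mathfrak r_1$ is $V_{a-1}$ tensored with a standard representation, and $\mathfrak r_2$ is $\Lambda^2V_{a-1}$ for orthogonal $\hat G$ and $S^2V_{a-1}$ for symplectic $\hat G$. Then $2s_0\equiv a-1$, respectively $2s_0\equiv a$, modulo $2$. This is the parity of the weights of $\mathfrak r_1$.
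\end{Rem}

\appendix
\section{Local Calculations}

We prove Theorem \ref{local}. The only relation between $H$ and the place $v$ that we use is that $\xi_{\beta,v}=1$ for all roots $\beta$ of $H$.

\subsection{Reduction to a support condition}
We may assume that $f$ is standard. Write $f=N_v(w_M,\eta_s)\tilde f$ with $\tilde f$ a standard section of $I_v(\lambda)$. Let
\[
\Sigma=\{\gamma>0:L_v(1,\xi_{\gamma,v})=\infty\},\qquad
a_w(\delta)=\Big(\prod_{\gamma\in\Sigma}\gamma\Big)N_v(w,\nu+\delta)\tilde f(1).
\]
By Section 1.2, $a_w\in R$ and
\begin{equation}\label{cong}
\gamma\mid a_w\ \text{ if }\gamma\in\Sigma\text{ and }w\gamma>0,\qquad a_w\equiv a_{ws_\beta}\bmod\beta\ \text{ if }\xi_{\beta,v}=1.
\end{equation}
Let $E$ be the sum of the root spaces for $\Sigma$, and let $n=\dim E$. Lemma \ref{sl2}(1) applies to $E$. In particular $\Sigma\subset\Phi_P$, so it suffices to prove that
\begin{equation}\label{goal}
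\big(t^{-n}a_w(t\omega)\big)_w\in\cA_c .
\end{equation}

We will use smooth varieties $Z$ with finitely many $\hat T$-fixed points and a projective equivariant map $\pi:Z\to\hg$. Put
\[
Z_*=\pi^{-1}(\fb_*),\qquad\Lambda(Z)=H^*_{\hat T}(Z,Z\setminus Z_*).
\]
The set $Z_*$ is the attracting set of a generic cocharacter that is positive on the roots of $\fb_*$. It is therefore paved by affine spaces, and $\Lambda(Z)$ is a free $R$-module. So $\Lambda(Z)$ embeds in $R^{Z^{\hat T}}$ and is the intersection of its localizations at the primes of height one.

By the localization theorem, its localization at a root $\gamma$ is that of $\Lambda(Z^\gamma)$, where $Z^\gamma$ is the fixed locus of $(\ker\gamma)^\circ$. In our examples, a subtorus on which no root is trivial has the same fixed points as $\hat T$. So the other primes impose no condition.

\subsection{Finite places}
Let $H_v\supset H$ be the connected subgroup with roots $\{\gamma:\xi_{\gamma,v}=1\}$, and let $B_v$ be its positive Borel subgroup. Here $\Sigma=\{\gamma>0:\xi_{\gamma,v}=\ab^{-1}\}$, so $E$ is $B_v$-stable. Put
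\[
Z=H_v\times_{B_v}E,\qquad\pi(h,a)=\operatorname{Ad}(h)a,\qquad z_0=(1,0).
\]
The fixed points are $uz_0$ with $u\in W_{H_v}$. Define $x|_{uz_0}=a_{w_*u}(u^{-1}\delta)$.

The positive-dimensional components of the loci $Z^\gamma$ are of two kinds. There are the projective lines in the zero section joining $uz_0$ to $s_\gamma uz_0$. There are also the lines of weight $u\gamma'$, with $\gamma'\in\Sigma$, in the fibre through $uz_0$. Such a line lies in $Z_*$ if $w_*u\gamma'<0$, and otherwise meets $Z_*$ only at $uz_0$. So the conditions for $x\in\Lambda(Z)$ are exactly \eqref{cong}.

Let $E'\subset\operatorname{Lie}H_v$ be an $\bS$-stable subspace dual to $[E,e]\cong E$ under the Killing form. Put $\sigma(a,y)=(\exp y,a)$ for $a\in E$ and $y\in E'$. Then $(e,\pi\sigma(a,y))=([a,e],y)$ up to terms of order three. Lemma \ref{sphere} gives \eqref{goal}.

\subsection{Real places}
Now the rank-one operators have infinitely many poles, and the preceding variety no longer suffices. We replace it by a variety of galleries, which we relate to $K_v$-types through category $\mathcal O$. Let $\fg$ be the complex Lie algebra of $G$. We take $\fk=\operatorname{Lie}(K_v)_\C$ to be spanned by the differences $X_\alpha-X_{-\alpha}$ in a Chevalley basis.

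\subsubsection*{Step 1: the sections}
Let $\kappa\in X^*(T)$ be dominant, with $\operatorname{sgn}\circ\kappa=\chi_v\circ\omega$. Let $V$ be the dual of the irreducible representation with highest weight vector $v_\kappa$, and put $\nu'=\nu+\kappa$. With $f^0$ the spherical vector, each $\phi\in V$ gives a standard section of $I_v(\nu+\delta)$,
\[
\tilde f^\phi(g)=\ip{g\phi,v_\kappa}\,f^0_{\nu'+\delta}(g).
\]
The space of their restrictions to $K_v$ grows when twice a dominant weight is added to $\kappa$. The union of these spaces is dense by the Stone--Weierstrass theorem, so it contains every $K_v$-finite vector. We may thus assume that $\tilde f=\tilde f^\phi$ and that $\Real\nu'$ is strictly dominant. We write $a^\phi_w$ for $a_w$.

Call a root $\gamma$ \emph{integral}, \emph{even} or \emph{odd} when $\ip{\nu',\gamma}$ is. Then $\Sigma$ is the set of positive odd roots with $\ip{\nu,\gamma}<0$. The roots of $H$ are even, and those in $\Delta_M$ are odd.

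\subsubsection*{Step 2: the variety}
Let $\hat G'\supset\hat G''\supset H$ be the connected subgroups of $\hat G$ with the integral and the even roots, and let $W'\supset W''$ be their Weyl groups. Let $\fb'$ be the positive Borel subalgebra of $\hg'$. Write $\hg'=\fp_0\oplus\fu$, where $\nu$ has non-negative eigenvalues on $\fp_0$ and negative ones on $\fu=\fu_{\rm ev}\oplus\fu_{\rm odd}$.

Choose a shortest sequence of adjacent Borel subalgebras containing $\fa$ which starts inside $\fp_0$ and ends at $\fb'$. Let $s_1,\dots,s_l$ be the corresponding simple reflections of $W'$. A \emph{gallery} is a tuple $(\fp,\fq_0,\dots,\fq_l)$, where $\fp$ is conjugate to $\fp_0$, the $\fq_i$ are Borel subalgebras of $\hg'$, $\fq_0\subset\fp$, and $\fq_i$ is equal or $s_i$-adjacent to $\fq_{i-1}$. The chosen sequence is a gallery $z_0$. Define
\[
\Gamma=\{\fp=\fp_0\},\qquad\bar Z=\{\fq_l\in\hat G''\fb'\},\qquad Z=\bar Z\cap\{\fp\in\exp(\fu_{\rm odd})\fp_0\},
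\]
and define $\pi:Z\to\fu_{\rm odd}$ by $\fp=\exp(\pi(z))\fp_0$.

The variety $\bar Z$ is smooth and projective. Its open subset where $\fp\in\exp(\fu)\fp_0$ is $\exp(\fu_{\rm ev})\times Z$. Hence $Z$ is a smooth $H$-variety and $\pi$ is projective. For $u\in W_H$, the only gallery in $\Gamma$ ending at $u\fb'$ is $uz_0$.

The space $[E,e]$ is even, with $\nu$-eigenvalues $\le0$. So it is dual to an $\bS$-stable subspace $E'\subset\hg''\cap\fp_0$. For small $a\in E\subset\fb'$ and $y\in E'$, let $\sigma(a,y)$ be the projection to $Z$ of $\exp(y)\exp(a)z_0\in\bar Z$. Up to terms of order three, $\pi\sigma(a,y)$ is the $\fu$-component of $a+[y,a]$. Since $(e,\fp_0)=0$ and $(e,a)=0$, condition \eqref{quadratic} holds.

\subsubsection*{Step 3: category $\mathcal O$}
For $x\in\fa$, let $\M(x)$ be the Verma module of $\fg$ over $R$ with highest weight $-w_*(x+\delta)-\rho$. For an integral root $\gamma$, with its sign chosen so that $w_*\gamma>0$, call $x$ \emph{upper} for $\gamma$ if $\ip{x,\gamma}<0$. In that case $\M(x)$ contains $\M(s_\gamma x)$ modulo $\gamma$.

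Let $\Theta$ be translation from the block of $\M(\nu)$ to the regular block of $\M(\nu')$, followed by the wall-crossing functors for $s_1,\dots,s_l$. Put $X=\Theta\M(\nu)$. It has a Verma flag with one factor $\M(y\nu')$ for each $\hat T$-fixed gallery in $\Gamma$ ending at $y\fb'$.

For a module $Y$ with a Verma flag, put
\[
\Psi(Y)=Y/\fk Y,\qquad\Wh(Y)=Y\Big/\sum_{\alpha\text{ simple}}(X_{-\alpha}-1)Y .
\]
Both functors are exact on such modules. Both send a Verma module to $R$, generated by the highest weight vector. We use two facts from \cite{So1,Fi}.
\begin{itemize}
\item[(O1)] Localized at an integral root $\gamma$, the module $X$ is a direct sum, over pairs $\{x,s_\gamma x\}$ with $x$ upper, of extensions
\[
0\to\M(x)\otimes A\to X'\to\M(s_\gamma x)\otimes A'\to0
\]
with $A$ and $A'$ free. At any other prime of height one it is a sum of Verma modules.
\item[(O2)] There is an isomorphism $\Wh(X)\cong H^*_{\hat T}(\Gamma)$. Over $\Frac R$, it matches the $\M(y\nu')$-isotypic part with the fixed galleries ending at $y\fb'$.
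\end{itemize}
Statement (O2) is usually given for Soergel's functor $\mathbb V$, which turns translation functors into restriction and induction. Modulo the maximal ideal of $R$, one has $\mathbb V\cong\Wh$ by \cite{Ba}. This isomorphism lifts to a natural transformation over $R$, because $\mathbb V$ is representable. The lift is an isomorphism on modules with Verma flags by Nakayama's lemma.

The module $\Psi(X)$ is graded by the root lattice of $G$ modulo $2$. The element $y\nu'-\nu'$ is divisible by $2$ in that lattice exactly when $y\in W''$. So the factors $\M(y\nu')$ with $y\in W''$ make up a direct summand $\Psi_0(X)$, which is free over $R$.

\begin{Lem}\label{compare}
There is an isomorphism $\Psi_0(X)\cong\Lambda(Z)$. Over $\Frac R$, it matches the $\M(y\nu')$-isotypic part with the fixed galleries ending at $y\fb'$.
\end{Lem}

\begin{proof}
Put $\mathcal B=\Wh(X)=H^*_{\hat T}(\Gamma)$. Let $\mathcal B^x$ be its projection to, and $\mathcal B_x$ its intersection with, the $\M(x)$-isotypic part. We identify both modules with the lattice whose localizations in height one are as follows.
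\begin{itemize}
\item[(a)] At an odd root $\gamma$, it is the direct sum over $x\in W''\nu'$ of $\gamma^{-1}\mathcal B_x$ if $x$ is upper, and of $\mathcal B^x$ otherwise.
\item[(b)] At any other prime, it is the projection of $\mathcal B$ to the sum of the parts with $x\in W''\nu'$.
\end{itemize}
This suffices, since both modules are free.

\emph{The algebraic side.} Fix $b$ with $b^4=-\frac14$ and a value of $\log b$. Consider the following variant of the normalizing factor of Jacquet's Whittaker function:
\[
g(\mu)=\prod_{\beta>0}\frac{b^{\ip{\mu,\beta}}}{\Gamma\big(\frac{1+\ip{\mu,\beta}}2\big)} .
\]
For $x\in W''\nu'$, the element $g_x=g(w_*(x+\delta))\in R$ is a unit times the product of the odd roots for which $x$ is upper. Over $\Frac R$, identify $\Wh(\M(x))$ with $\Psi(\M(x))$ by multiplication by $g_x$.

If $\gamma$ is odd, at most one of $x$ and $s_\gamma x$ lies in $W''\nu'$. Then (a) follows from (O1) and exactness. At a prime that is not an integral root, (b) is immediate.

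Let $\gamma$ be even and $x\in W''\nu'$ upper. Let $S\in\M(x)$ lift the singular vector modulo $\gamma$ that generates $\M(s_\gamma x)$. The Casimir eigenvalues on these two Verma modules differ by a unit times $\gamma$. So in (O1), a highest weight vector $1\otimes a'$ of the quotient lifts to $(\gamma^{-1}m,1\otimes a')$, where $m\in\M(x)\otimes A$ is singular modulo $\gamma$. We may take $m=S\otimes\varphi(a')$ with $\varphi(a')\in A$. Thus $\Wh(X')$ is spanned by $A$ and the vectors $(\gamma^{-1}\Wh(S)\varphi(a'),a')$, and likewise for $\Psi$. So (b) follows from
\begin{equation}\label{cocycle}
\Wh(S)\,g_x\equiv\Psi(S)\,g_{s_\gamma x}\pmod\gamma .
\end{equation}

We prove \eqref{cocycle} on the whole hyperplane $\ip{\mu,\beta}=-k$. Here $\beta=w_*\gamma>0$, the integer $k>0$ is even, and the Verma module has highest weight $-\mu-\rho$. On this hyperplane $S$ can be chosen polynomial in $\mu$. The ratio $g(\mu)/g(s_\beta\mu)$ is rational, since the arguments of the gamma functions differ by integers. So it suffices to treat the Zariski dense set of regular $\mu\in2X^*(T)$.

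At such $\mu$, the function $g$ is non-zero on $W\mu$. If $\beta$ is simple, corresponding to the root $\alpha$ of $G$, then $S=X_{-\alpha}^k$ and $\Wh(S)=1$. The relation $\Psi(X_{-\alpha}^{i+1})=i(k-i)\Psi(X_{-\alpha}^{i-1})$ gives
\[
\Psi(S)=\big((k-1)!!\big)^2=b^{-2k}\,\frac{\Gamma(\frac{1+k}2)}{\Gamma(\frac{1-k}2)}=\frac{g(\mu)}{g(s_\beta\mu)} .
\]
For general $\beta$, both Verma modules embed in the dominant one of their block through chains of such simple embeddings. These induce isomorphisms on $\Wh$ and $\Psi$ that commute with multiplication by $g$. Homomorphisms between Verma modules are unique up to a scalar, so \eqref{cocycle} follows.

\emph{The geometric side.} Let $D=\eu\big(\fu_{\rm odd}/(\fu_{\rm odd}\cap\fb_*)\big)$. This is the product of the odd roots for which $\nu$ is upper. We check (a) and (b) for $D^{-1}\Lambda(Z)$. Only integral roots $\gamma$ need an argument.

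Each component of $\Gamma^\gamma$ is $(\mathbb P^1)^m$ for some $m\ge0$. Indeed, a gallery in it is determined by the Borel subalgebras $\fq_i\cap\mathfrak{sl}_2(\gamma)$. Consecutive ones must agree unless the wall of that step is $\gamma$. The first is free if $\ip{\nu,\gamma}=0$, and is determined by $\fp$ otherwise.

If $\gamma$ is even, then $\fu_{\rm odd}^\gamma=0$ and $\hat G''\fb'$ is stable under $SL_2(\gamma)$. So $Z^\gamma$ is the union of the components of $\Gamma^\gamma$ ending in $\hat G''\fb'$. This gives (b).

If $\gamma$ is odd, then $\fq_l$ must be a $\hat T$-fixed point of $\hat G''\fb'$, and each component allows at most one such point. Let it correspond to $x$.

For $m\ge1$, the condition fixes the last coordinate. The resulting component of $Z^\gamma$ is $\fu_{\rm odd}^\gamma\times(\mathbb P^1)^{m-1}$, and it contributes $H^*_{\hat T}((\mathbb P^1)^{m-1})$ to $D^{-1}\Lambda(Z)$. This is also the contribution of $(\mathbb P^1)^m$ to both $\mathcal B^x$ and $\gamma^{-1}\mathcal B_x$.

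For $m=0$, the condition forces $\fp=\fp_0$, so the component is a point and contributes $D^{-1}R$. In this case $x$ is upper exactly when $\nu$ is, that is, when $\gamma\mid D$. This gives (a).
\end{proof}

\subsubsection*{Step 4: comparison with $V$}

\begin{Lem}\label{summand}
The modules $X$ and $\M(\nu)\otimes V$ have a common direct summand $X_0$ containing the Verma factors $\M(u\nu')$ for all $u\in W_H$. Each of these factors occurs once in $X$ and once in $\M(\nu)\otimes V$.
\end{Lem}

\begin{proof}
The multiplicities follow from the uniqueness of $uz_0$ and the fact that $u\kappa$ is an extremal weight. For the first claim we use the results of Bernstein and Gelfand \cite[\S3]{BG}. A projective functor is a sum of indecomposable ones. These are determined by their values on a dominant Verma module, which are indecomposable projectives. Moreover, projective functors commute with $W$ on the Grothendieck group.

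Work modulo the maximal ideal of $R$, and choose $y_0\in W'$ with $\M(y_0\nu)$ dominant. Consider the projective modules $\Theta\M(y_0\nu)$ and $\M(y_0\nu)\otimes V$. Their Verma factors $\M(x)$ satisfy $|x-y_0\nu|\le|\kappa|$. For the second module this is clear. For the first it holds because the distance between a dominant weight and the $y$-translate of another increases with $y$ in the Bruhat order.

Let $W_\nu$ be the stabilizer of $\nu$. Both modules contain the factors $\M(x)$ with $x\in y_0W_\nu\nu'$, and these attain the bound. Let $x_1$ be the element of this set that is upper for no root orthogonal to $y_0\nu$. Reflecting an upper weight in $\gamma$ does not decrease its distance from $y_0\nu$, and increases it unless $\ip{y_0\nu,\gamma}=0$. So neither module has a factor below $\M(x_1)$ in the linkage order. Hence both have the projective cover of $\M(x_1)$ as a summand. By BGG reciprocity, this cover contains every $\M(x)$ with $x\in y_0W_\nu\nu'$.

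Thus the two functors share an indecomposable summand $\Theta_0$. Apply it to $\M(\nu)$ modulo each power of the maximal ideal, and pass to the limit. By the compatibility with $W$, the resulting module $X_0$ has the required factors.
\end{proof}

\subsubsection*{Step 5: conclusion}
For $\phi\in V$, let $x^\phi$ be the image of $1\otimes\phi$ under
\[
\Psi(\M(\nu)\otimes V)\twoheadrightarrow\Psi_0(X_0)\hookrightarrow\Psi_0(X)\cong\Lambda(Z).
\]
Fix $u\in W_H$. The $K_v$-map $\phi\mapsto N_v(w_*u,\nu+u^{-1}\delta)\tilde f^\phi$ takes values in the principal series with parameter $w_*(\nu+\delta)$. Taking left derivatives at the identity turns it into a $\fk$-invariant functional on $\M(\nu)\otimes V$, with values in $\Frac R$.

Before $N_v$ is applied, this $K_v$-map is the image of the spherical vector under an intertwining map
\[
\operatorname{Ind}(\ab^{\nu'+u^{-1}\delta})\to I_v(\nu+u^{-1}\delta)\otimes V^*.
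\]
So the functional is an eigenvector for the centre of $U(\fg)$. Over $\Frac R$, it therefore factors through the summand $\M(u\nu')$. This summand has multiplicity one, so
\begin{equation}\label{eps}
a^\phi_{w_*u}(u^{-1}\delta)=\varepsilon_u\cdot x^\phi|_{uz_0},\qquad\text{with $\varepsilon_u\in\Frac R$ independent of }\phi .
\end{equation}

The elements $1\otimes\phi$ generate $\Psi(\M(\nu)\otimes V)$. So, by Lemma \ref{summand}, the values $x^\phi|_{uz_0}$ generate the ideal $\Lambda(Z)|_{uz_0}$. By the proof of Lemma \ref{compare}, this is the unit ideal at every prime of height one, except at odd roots $\gamma\mid D$ that are walls of $uz_0$. There it is generated by $\gamma$.

Such a root, with $w_*\gamma>0$, has $\ip{\nu,\gamma}<0$. The minimal gallery $uz_0$ crosses its wall once, so $\gamma$ is a root of $u\fb'$. Hence $u^{-1}\gamma\in\Sigma$, and by \eqref{cong} the root $\gamma$ divides the left side of \eqref{eps}. It follows that $\varepsilon_u\in R$.

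Let $\beta$ be a root of $H$. Modulo $\beta$, both the left side of \eqref{eps} and $x^\phi|_{uz_0}$ are unchanged when $u$ is replaced by $s_\beta u$. Since $\beta$ is even, some $x^\phi|_{uz_0}$ is prime to $\beta$. Hence $\varepsilon_u\equiv\varepsilon_{s_\beta u}\bmod\beta$. By \eqref{GKM}, the tuple $(a^\phi_w)_{w\in c}$ is the product of $(x^\phi)^\flat$ with a class on $\cF_c$. Lemma \ref{sphere} and Step 2 now give \eqref{goal}.

\subsection{Complex places}
Here $\chi_v=1$. We reduce to the real case with trivial character. Let $U(\fg)$ act by holomorphic right derivatives. For $\Real(s)\gg0$ the spherical vector $f^0_s$ is cyclic. Being $K_v$-fixed, it is then cyclic under $U(\fg)$ alone. The action is polynomial in $s$, so
\[
f_s=p(s)^{-1}A(s)f^0_s,\qquad 0\ne p\in\C[s],\quad A\in U(\fg)[s].
\]
Let $D_s$ be the twisted algebraic differential operator on $P\backslash G$ defined by $p(s)^{-1}A(s)$. We claim that it is regular at $s_0$.

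If not, its leading Laurent coefficient $D\ne0$ kills $f^0_{s_0}$, and hence also the antiholomorphic derivatives of $f^0_{s_0}$. The value of $D$ at the base point lies in the scalar generalized Verma module with highest weight $-s_0\omega+\rho_M-\rho$. The vector $f^0_{s_0}$ defines a non-zero invariant pairing of this module with its antiholomorphic counterpart, and the value of $D$ lies in the radical.

But this module is simple, by Vogan's Casimir argument \cite{Vo}. Indeed, suppose that a singular vector has weight lower by $\tau\ne0$. Then $(\omega,\tau)>0$ and $-\tau$ is $M$-dominant. Equality of the Casimir eigenvalues gives
\[
2s_0(\omega,\tau)-2(\rho_M,\tau)+(\tau,\tau)=0,
\]
although the left side has positive real part. So $D$ vanishes at the base point. Translating by $K_v$ gives $D=0$, a contradiction.

Let $A^0(s)$ be the component of $A(s)$ of $T$-weight zero. The operator defined by $p(s)^{-1}A^0(s)$ is the $T$-average of $D_s$, so it is also regular at $s_0$. Applied to the spherical section for $G(\mathbb R)$, it gives a $K$-finite section $f'_s$ that is holomorphic at $s_0$. The normalized operators preserve spherical vectors. So $N_{w,\C}(s)f_s(1)$ and $N_{w,\mathbb R}(s)f'_s(1)$ both equal $p(s)^{-1}$ times the Harish-Chandra projection of $A^0(s)$, evaluated at $w\eta_s+\rho$. The real case now applies, and the proof of Theorem \ref{local} is complete. \qed

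\end{document}
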